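\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Surj}{\mathrm{Surj}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}
\title{\textbf{\textsc{The stable homology of congruence subgroups of odd level in braid groups}}}
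\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every odd $\ell$, the level $\ell$ congruence subgroup of the braid group $\B_n$ has the same rational homology as $\B_n$ in each degree $k$ such that $n\geq 27k+11$. As a consequence, the Hurwitz spaces of the groups $A\rtimes\Z/2$, with $A$ abelian of odd order, have a stable range which does not depend on $A$. It follows that the Cohen--Lenstra $A$-moment over $\F_q(t)$ takes its predicted value as soon as $q>(2|A|)^{18}$. We recover the homology of the congruence subgroup from the homology of $\B_n$ with twisted coefficients factoring through the finite Burau quotient, using a decomposition result for this twisted homology.
\end{abstract}

\section*{Introduction}

Passing from $Sp_{2g}(\Z)$ to a congruence subgroup does not change the rational homology in low degrees, by a theorem of Borel \cite{Borel}. Putman \cite{Putman} proves the same for mapping class groups, when the genus is at least quadratic in the degree. We consider this problem for braid groups, and hence for moduli spaces of hyperelliptic curves. The congruence subgroup $\B_n[\ell]$ of the braid group $\B_n$ is the kernel of the Burau representation evaluated at $-1$ and reduced modulo $\ell$. The quotients $\B_n/\B_n[\ell]$ are known \cite{ACampo,BM,BPS}, generating sets are given in \cite{BH}, and the first rational homology of $\B_n[4]$ is computed in \cite{KM}; see also the problem list \cite{Margalit}. To our knowledge, the stable homology of $\B_n[\ell]$ has not been determined for any odd $\ell\geq3$.

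The closest results concern Hurwitz spaces. Let $A$ be a finite abelian group of odd order, and let $\Hur_n(A)$ be the space of pointed $(A\rtimes\Z/2)$-covers of a disc with $n$ branch points, whose local monodromies are involutions. Ellenberg, Venkatesh and Westerland \cite{EVW} prove rational homological stability for these spaces. Landesman and Levy \cite{LL} show that each component has the rational homology of $\B_n$ in degree $k$ if $n>Ik+J$. In both works \emph{the constants depend on $A$}. Recently, Ma \cite{Ma} has given a method to approach the optimal slope for a given group by a finite computation. The group $\B_n[\ell]$ is the fundamental group of a component of $\Hur_n(A)$ for a group $A$ whose rank grows with $n$, so it lies outside these ranges. We prove:

\begin{thmA}[Theorem \ref{thm:main} and Corollary \ref{cor:hyp}]
Let $\ell\geq3$ be odd.
\begin{enumerate}
\item If $n\geq27k+11$, the inclusion induces an isomorphism
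\[
H_k(\B_n[\ell],\Q)\cong H_k(\B_n,\Q).
\]
Hence, in this range, $H_k(\B_n[\ell],\Q)$ is $\Q$ for $k\leq1$ and is zero for $k\geq2$.
\item Let $\Delta_g[\ell]$ be the level $\ell$ subgroup of the hyperelliptic mapping class group of a closed surface of genus $g$. Then $H_k(\Delta_g[\ell],\Q)=0$ if $k\geq1$ and $2g\geq27k+10$.
\end{enumerate}
\end{thmA}

The range is linear and independent of $\ell$. The level has to be odd: for even $\ell$, the group $\B_n[\ell]$ has finite index in the pure braid group, so its first Betti number is at least $\binom n2$. We also remove the dependence on $A$ in the theorems of \cite{EVW,LL}, which makes their arithmetic consequence polynomial in $|A|$.

\begin{thmB}[Theorem \ref{thm:hurwitz}, Corollary \ref{cor:uniform} and Theorem \ref{thm:CL}]
Let $A$ be a finite abelian group of odd order, generated by $r$ elements.
\begin{enumerate}
\item Each component of $\Hur_n(A)$ has the rational homology of $\B_n$ in degree $k$ as soon as
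\[
n\geq\min(27k+11,\;2r+9k+11).
\]
\item Let $q$ be an odd prime power such that $|A|$ is coprime to $q(q-1)$. For odd $n$, the average number of surjections from the class group of $\F_q[t,\sqrt f]$ to $A$, over the monic squarefree polynomials $f$ of degree $n$, is
\[
1+O_{A,q}\Big(\big(2|A|\,q^{-1/18}\big)^n\Big).
\]
\end{enumerate}
\end{thmB}

For a fixed odd prime $\ell$, we deduce that the upper and lower densities of class numbers prime to $\ell$ differ from the Cohen--Lenstra value by at most $q^{-c\log q}$, for some $c>0$ and all large $q$ as above (Corollary \ref{cor:density}). We do not claim that the constants in Theorems A and B are optimal.

A related setting appears in the work of Souli\'e \cite[Section 3]{Soulie}, which builds on that of Djament and Vespa \cite{DV}. Given a family of groups with finite quotients, he expresses the stable homology with coefficients factoring through these quotients in terms of the homology of the kernels, as a colimit over Quillen's bracket construction. For the quotients $\B_n\to\mathfrak S_n$ the kernels are understood, and he deduces the twisted homology. We go in the opposite direction for the quotients $Q_n=\B_n/\B_n[\ell]$, where the kernels are the unknown. As in his proof, the test coefficients are the projective generators $\C[Q_n/Q_{n-j}]$ of the bracket construction. The following result says how many of them are needed in a given degree. We denote by $Y_j(m)$ the homology of the Koszul complex formed by these generators (Definition \ref{def:koszul}).

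\begin{thmC}[Theorem \ref{thm:decomposition}, Propositions \ref{prop:line} and \ref{prop:rank}]
For each complex representation $V$ of $Q_n$, there is a spectral sequence
\[
\bigoplus_{j+h=*}Y_j(m)\underset{Q_m}{\otimes}H_h(\B_{n-m},V)\;\Longrightarrow\;H_*(Q_n,V),\qquad 0\leq m\leq n.
\]
For $m\geq1$, we have $Y_j(m)=0$ unless $j\geq2$ and $m\leq3j+3$. If $n\geq9k$, every irreducible constituent of $H_k(\B_n[\ell],\C)$ has a nonzero vector fixed by $Q_{n-9k}$.
\end{thmC}

Theorem C reduces Theorem A to Hurwitz spaces with $A$ of rank $9k$. The same spectral sequence then proves that their homology stabilises in a uniform range. The theorem of Landesman and Levy is an essential input, but we only use it in the limit $n\to\infty$.

Several ideas come from other works. Comparing a family of groups with a family of quotients to obtain a uniform range is the method of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}, who treat algebraic coefficients; our spectral sequence is an explicit form of it. Sierra and Wahl \cite{SW} prove connectivity results of slope $1/3$ for the algebraic arc complexes which underlie $Y_j(m)$; we give a short independent proof of the rational statement that we need. The stabilisation operator and the homotopy of Section \ref{subsec:coeff} are adapted from \cite{EVW}. The link between twisted stability and the homology of congruence subgroups also appears in \cite{PS}.

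Section \ref{sec:framework} sets up the Burau quotients and states the known results that we use. Section \ref{sec:decomp} constructs the spectral sequence and proves the vanishing of $Y_j(m)$. Section \ref{sec:stable} contains the two inductions on the homological degree, followed by the applications.

\paragraph{General notations.}
We fix an odd integer $\ell\geq3$ and write $R=\Z/\ell$. Representations are complex and are left modules unless otherwise stated. For a group $G$ and a representation $V$, the coinvariants are denoted by $V_G$; this functor is exact if $G$ is finite. The Artin generators of $\B_n$ are $\sigma_1,\ldots,\sigma_{n-1}$, and the juxtaposition of braids is denoted by $\times$. By Arnol'd \cite{Arnold}, if $n\geq2$, then $H_k(\B_n,\Q)$ is $\Q$ for $k\leq1$ and is zero otherwise.

\tableofcontents

\section{Categorical framework}\label{sec:framework}

This section introduces the quotients $Q_n$, the representations used as test coefficients, and two chain complexes.

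\paragraph{The Burau quotients.}
Let $E_n$ be the free $R$-module with basis $e_1,\ldots,e_n$. We equip it with a linear form $\varepsilon$ and an alternating form, given by
\[
\varepsilon(e_i)=1,\qquad\langle e_i,e_j\rangle=1\ \text{ for }i<j.
\]
Let $Q_n$ be the group of automorphisms of $E_n$ which preserve both forms. It contains the transvections $x\mapsto x+c\langle x,w\rangle w$, for $w\in\ker\varepsilon$ and $c\in R$. We let $\sigma_i$ act by the transvection with $w=e_i-e_{i+1}$ and $c=1$. It sends $e_i$ to $e_{i+1}$, sends $e_{i+1}$ to $2e_{i+1}-e_i$, and fixes the other basis vectors. This is the unreduced Burau representation at $-1$, and its kernel is $\B_n[\ell]$.

Let $v_n=e_1-e_2+\cdots\pm e_n$. If $n$ is odd, then $v_n$ spans the radical, $E_n=\ker\varepsilon\oplus Rv_n$, and $Q_n=Sp(\ker\varepsilon)$. If $n$ is even, then $E_n$ is symplectic, $\varepsilon=\langle v_n,-\rangle$, and $Q_n$ is the stabiliser of $v_n$ in $Sp(E_n)$.

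\begin{thm}[\cite{ACampo,BM,BPS}]\label{thm:onto}
For odd $\ell$, the morphism $\B_n\to Q_n$ is surjective.
\end{thm}

Block sums define inclusions $Q_m\times Q_{n-m}\subset Q_n$, compatible with the juxtaposition of braids. Hence the groups $Q_n$ form a braided monoidal groupoid $\mathcal Q$. In its bracket construction $\mathfrak U\mathcal Q$, the set of morphisms from $j$ to $n$ is $Q_n/Q_{n-j}$ (see \cite[Section 1]{Soulie}). The copies of $Q_m$ which act on $m$ consecutive coordinates are all conjugate in $Q_n$. Unless otherwise stated, we use the first $m$ coordinates.

\begin{lem}\label{lem:stabilisers}
The stabiliser of $e_n$ in $Q_n$ is $Q_{n-1}$. The stabiliser of the projection $E_n\to R^j$ onto the last $j$ coordinates is $Q_{n-j}$.
\end{lem}

\begin{proof}
The first statement follows from the equality $E_{n-1}=\{x\mid\langle x,e_n\rangle=\varepsilon(x)\}$. For the second one, $Q_{n-j}$ clearly fixes the projection. Conversely, an element $\gamma$ which fixes the projection preserves $E_{n-j}$, hence also
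\[
E'=\{y\in E_n\mid\langle x,y\rangle=\varepsilon(x)\varepsilon(y)\text{ for all }x\in E_{n-j}\}.
\]
For $y=\sum c_he_h$ we have $\langle e_i,y\rangle-\varepsilon(y)=-c_i-2\sum_{h<i}c_h$. So $E'$ is spanned by the last $j$ basis vectors. For $i>n-j$, the vector $\gamma e_i-e_i$ lies in $E'\cap E_{n-j}=0$.
\end{proof}

Since $Q_n$ is finite, the Lyndon--Hochschild--Serre spectral sequence collapses, as in \cite[Section 3.2]{Soulie}. For each representation $V$ of $Q_n$, it gives
\begin{equation}\label{eq:kernel}
H_k(\B_n,V)\cong\big(H_k(\B_n[\ell],\C)\otimes V\big)_{Q_n}.
\end{equation}
Thus an irreducible $V$ has nonzero homology in degree $k$ exactly when its dual occurs in $H_k(\B_n[\ell],\C)$.

\paragraph{Hurwitz representations.}
Let $A$ be a finite $R$-module. The group $Q_n$ acts on $A^n=\Hom_R(E_n,A)$, and $\sigma_i$ acts on the entries $i$ and $i+1$ by
\begin{equation}\label{eq:hurwitz}
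(a,b)\longmapsto(2a-b,a).
\end{equation}
This is the Hurwitz action on tuples of involutions of $A\rtimes\Z/2$, and $\Hur_n(A)$ is the homotopy quotient of $A^n$ by $\B_n$. We write $X_A(n)=\C[A^n]$. As a representation of $Q_m\times Q_{n-m}$, it is equal to $X_A(m)\otimes X_A(n-m)$.

For $n\geq1$, the \emph{span} of $\varphi\in A^n$ is the set $\varphi(\varepsilon^{-1}(1))$. It is the smallest coset of a subgroup of $A$ containing all the entries of $\varphi$, and it only depends on the orbit of $\varphi$.

\begin{lem}\label{lem:test}
An irreducible representation of $Q_n$ with a nonzero vector fixed by $Q_{n-j}$ is a direct summand of $X_A(n)$ for $A=R^j$.
\end{lem}

\begin{proof}
It is a summand of $\C[Q_n/Q_{n-j}]$ by Frobenius reciprocity. By Lemma \ref{lem:stabilisers}, the set $Q_n/Q_{n-j}$ is an orbit in $A^n$.
\end{proof}

\begin{thm}[Landesman--Levy \cite{LL}]\label{thm:LL}
Let $A$ be a finite abelian group of odd order and let $k\geq0$. For all sufficiently large $n$ and each $\B_n$-orbit $O\subset A^n$, the augmentation induces an isomorphism $H_k(\B_n,\C[O])\cong H_k(\B_n,\C)$.
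\end{thm}

This is proved in \cite{LL} for the tuples which generate $A\rtimes\Z/2$, that is, for those with span $A$. The other orbits reduce to this case for a subgroup of $A$, because translating all the entries by a fixed element commutes with \eqref{eq:hurwitz}.

\paragraph{The Salvetti complex.}
For $\mu,\nu\geq0$, we define
\[
S_{\mu,\nu}=\sum_w\mathrm{sgn}(w)\,\tilde w\in\Z[\B_{\mu+\nu}].
\]
Here $w$ runs over the shortest representatives of the cosets $(\mathfrak S_\mu\times\mathfrak S_\nu)w$, and $\tilde w$ is the positive braid lifting a reduced word for $w$. In particular $S_{0,\nu}=S_{\mu,0}=1$ and
\[
S_{1,j-1}=1-\sigma_1+\sigma_1\sigma_2-\cdots\pm\sigma_1\cdots\sigma_{j-1}.
\]
We have
\begin{equation}\label{eq:assoc}
(S_{\mu,\nu}\times1)\,S_{\mu+\nu,\rho}=(1\times S_{\nu,\rho})\,S_{\mu,\nu+\rho},
\end{equation}
since both sides are the signed sum of the lifts of the shortest coset representatives for $\mathfrak S_\mu\times\mathfrak S_\nu\times\mathfrak S_\rho$.

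Let $V$ be a representation of $\B_n$. For each composition $\lambda=(\lambda_1,\ldots,\lambda_s)$ of $n$ into positive parts, we take a copy $V[\lambda]$ of $V$ in degree $n-s$. Let $C(n,V)$ be the direct sum of these spaces, with the differential
\[
\delta(v[\lambda])=\sum_{i=1}^s\ \sum_{\substack{\mu+\nu=\lambda_i\\ \mu,\nu\geq1}}(-1)^{(\lambda_1-1)+\cdots+(\lambda_{i-1}-1)+(\mu-1)}\,(S_{\mu,\nu}v)[\lambda_1,\ldots,\lambda_{i-1},\mu,\nu,\lambda_{i+1},\ldots,\lambda_s].
\]
In this formula, $S_{\mu,\nu}$ acts on the strands of the $i$-th part.

\begin{thm}[\cite{Squier,DCS}]\label{thm:salvetti}
The complex $C(n,V)$ computes $H_*(\B_n,V)$. The maps induced by the inclusion $\B_n\subset\B_{n+1}$ are obtained by appending a part equal to $1$.
\end{thm}

\begin{defn}\label{def:koszul}
The \emph{Koszul complex} $Z(m)$ is the complex of right $Q_m$-modules with
\[
Z(m)_j=\C[Q_{m-j}\backslash Q_m],\qquad0\leq j\leq m.
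\]
Its differential in degree $j$ is the left multiplication by $S_{1,j-1}$, acting on the last $j$ strands. We write $Y_j(m)=H_j(Z(m))$.
\end{defn}

The square of the differential vanishes by \eqref{eq:assoc}: we have $(1\times S_{1,j-2})S_{1,j-1}=(S_{1,1}\times1)S_{2,j-2}$, and $S_{1,1}=1-\sigma_{m-j+1}$ becomes zero in $Z(m)_{j-2}$. For a representation $V$ of $Q_m$, the term of degree $j$ in $Z(m)\otimes_{Q_m}V$ is $V_{Q_{m-j}}$.

\section{Twisted homology for the Burau quotients}\label{sec:decomp}

We first compare the twisted homologies of $\B_n$ and $Q_n$. The difference between them is measured by the modules $Y_j(m)$, which we bound in Section \ref{subsec:coeff}.

\subsection{A general decomposition result}

\textbf{In this subsection, $V$ is any representation of $Q_n$, and $\B_{n-m}$ acts through the last $n-m$ strands.} This action commutes with that of $Q_m$.

Consider the triples $(i,j,\lambda)$, where $i,j\geq0$ and $\lambda$ is a composition of $n-i-j$, which is empty if $i+j=n$. They divide the strands into a block of size $i$, a block of size $j$, and the parts of $\lambda$. We put
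\[
D(V)=\bigoplus_{(i,j,\lambda)}V_{Q_i}[i\,|\,j\,|\,\lambda].
\]
The degree of a summand is $j$ plus the degree of $\lambda$. We define $d=d_1+d_2+d_3$ by
\begin{align*}
d_1\big(v[i\,|\,j\,|\,\lambda]\big)&=-(S_{1,j-1}v)[i+1\,|\,j-1\,|\,\lambda],\\
d_2\big(v[i\,|\,j\,|\,\lambda]\big)&=\sum_{\nu=1}^j(-1)^{j-\nu}(S_{j-\nu,\nu}v)[i\,|\,j-\nu\,|\,\nu,\lambda],
\end{align*}
and by letting $d_3$ be $(-1)^j\delta$, applied to $v[\lambda]$. The elements $S$ in $d_1$ and $d_2$ act on the block of size $j$, and $d_1=d_2=0$ if $j=0$. These maps are well defined, since all the braids involved commute with $Q_i$.

\begin{lem}
We have $d^2=0$.
\end{lem}

\begin{proof}
We know that $d_1^2=d_3^2=0$. The maps $d_1$ and $d_3$ involve disjoint strands, and they anticommute because of the sign $(-1)^j$.

In $d_1d_2$ and $d_2d_1$, the components with target $[i+1\,|\,j-\nu-1\,|\,\nu,\lambda]$ are given by the same element by \eqref{eq:assoc}. Their signs are $-(-1)^{j-\nu}$ and $-(-1)^{j-1-\nu}$, so they cancel.

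It remains to consider $d_2^2+d_2d_3+d_3d_2$. The components which split a part of $\lambda$ and create a part $\nu$ have the relative signs $(-1)^\nu$ in $d_2d_3$ and $(-1)^{\nu-1}$ in $d_3d_2$. The components with target $[i\,|\,j-\mu-\nu\,|\,\mu,\nu,\lambda]$ have the signs $(-1)^\mu$ in $d_2^2$ and $(-1)^{\mu-1}$ in $d_3d_2$, and are given by the same element by \eqref{eq:assoc}.
\end{proof}

\begin{thm}\label{thm:decomposition}
The complex $D(V)$ has the following properties.
\begin{enumerate}
\item The augmentation $D(V)\to V_{Q_n}$, which sends $v[i\,|\,0\,|\,1,\ldots,1]$ to the class of $v$, is a quasi-isomorphism.
\item The summands with $i+j\leq m$ form a subcomplex $F_m$. We have $F_0=C(n,V)$ and
\[
F_m/F_{m-1}\cong Z(m)\underset{Q_m}{\otimes}C(n-m,V).
\]
Hence $H_h(F_m/F_{m-1})\cong\bigoplus_jY_j(m)\otimes_{Q_m}H_{h-j}(\B_{n-m},V)$.
\end{enumerate}
\end{thm}

\begin{proof}
The formulas in degree $1$ show that the augmentation is a chain map. The map $d_1$ increases $i$, whereas $d_2$ and $d_3$ preserve it, so we may filter $D(V)$ by $i$. Consider the graded piece for some $i<n$. It has a subcomplex given by $j=0$, with quotient given by $j\geq1$. The component of the differential from the quotient to the subcomplex is
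\[
v[i\,|\,j\,|\,\lambda]\longmapsto v[i\,|\,0\,|\,j,\lambda].
\]
This map is bijective, so the graded piece is acyclic. Therefore the subcomplex given by $i=n$, which is $V_{Q_n}$ in degree $0$, is quasi-isomorphic to $D(V)$. The augmentation restricts to the identity on it, which proves the first statement.

The map $d_2$ decreases $i+j$, whereas $d_1$ and $d_3$ preserve it. So $F_m$ is a subcomplex, and the differential of $F_m/F_{m-1}$ is $d_1+d_3$. Rescaling each summand by $(-1)^j$ identifies this complex with the tensor product. The last formula is the K\"unneth formula over the semisimple ring $\C[Q_m]$.
\end{proof}

\subsection{Properties of the twisted coefficients}\label{subsec:coeff}

\textbf{In this subsection, $A$ is an $R$-module generated by $r$ elements.} Every subgroup of $A$ is then also generated by $r$ elements.

\paragraph{Orbits.}
For a coset $P$ of a subgroup of $A$, let $\Omega_n(P)$ be the set of $Q_n$-orbits of tuples in $A^n$ with span $P$. For $a\in P$, appending $a$ to a tuple defines a map $s_a:\Omega_{n-1}(P)\to\Omega_n(P)$.

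\begin{lem}\label{lem:orbits}
The map $s_a:\Omega_{n-1}(P)\to\Omega_n(P)$ is injective for $n\geq2$, and bijective for $n\geq2r+3$.
\end{lem}

\begin{proof}
Let $\varphi:E_n\to A$ have span $P$, and put $K=\ker\varepsilon\cap\ker\varphi$. We say that $e\in E_n$ is \emph{admissible} for $\varphi$ if
\[
\varepsilon(e)=1,\qquad\varphi(e)=a,\qquad\langle K,e\rangle=R.
\]

\emph{Step 1. Assume that $\varphi(e_n)=a$. Then $e_n$ is admissible if and only if $\varphi|_{E_{n-1}}$ has span $P$.}
If the restriction has span $P$, choose $y\in E_{n-1}$ with $\varepsilon(y)=1$ and $\varphi(y)=a$. Then $y-e_n\in K$ and $\langle y-e_n,e_n\rangle=1$. Conversely, assume that $e_n$ is admissible and let $b\in P$. Choose $x\in E_n$ with $\varepsilon(x)=1$ and $\varphi(x)=b$. After adding an element of $K$ to $x$, we have $\langle x,e_n\rangle=1=\varepsilon(x)$, which means that $x\in E_{n-1}$.

\emph{Step 2. The stabiliser of $\varphi$ in $Q_n$ is transitive on admissible vectors.}
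Let $e$ and $e'$ be admissible, so that $e+K=e'+K$. The functions $\langle e,-\rangle$ and $\langle e',-\rangle$ are surjective affine maps from $e+K$ to $R$. For a prime $p$ dividing $\ell$, each of them vanishes modulo $p$ on a proportion $1/p<1/2$ of $e+K$. By the Chinese remainder theorem, there is $y\in e+K$ such that $\langle e,y\rangle$ and $\langle e',y\rangle$ are both units. Since $y-e\in K$, the transvection
\[
x\longmapsto x+\langle e,y\rangle^{-1}\langle x,y-e\rangle(y-e)
\]
lies in $Q_n$ and fixes $\varphi$. It sends $e$ to $y$. In the same way, we can send $e'$ to $y$.

\emph{Step 3. Admissible vectors exist if $n\geq2r+3$.}
Let $L=\ker\varepsilon$, and let $p$ be a prime dividing $\ell$. In the basis $(e_i-e_{i+1})_i$ of $L/pL$, the Gram matrix is tridiagonal, with entries $\pm1$ next to the diagonal. Its radical thus has dimension at most $1$, so isotropic subspaces have dimension at most $n/2$. As $L/K$ is a subgroup of $A$, the image of $K$ in $L/pL$ has dimension at least $n-1-r>n/2$. This image is therefore not isotropic. By the Chinese remainder theorem, there are $w,w'\in K$ such that $\langle w,w'\rangle$ is a unit. Choose $e$ with $\varepsilon(e)=1$ and $\varphi(e)=a$. After adding a multiple of $w'$ to $e$, we have $\langle w,e\rangle=1$.

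We now prove injectivity. Suppose that $(\psi',a)=(\psi,a)\circ\gamma$, where $\gamma\in Q_n$ and where $\psi,\psi'\in A^{n-1}$ have span $P$. By Step 1, both $e_n$ and $\gamma e_n$ are admissible for $(\psi,a)$. By Step 2, we may assume that $\gamma e_n=e_n$. Then $\gamma\in Q_{n-1}$ by Lemma \ref{lem:stabilisers}, so $\psi$ and $\psi'$ are in the same orbit.

For surjectivity, Step 3 gives a vector $e$ which is admissible for $\varphi$. Both $e$ and $e_n$ are admissible for the zero map $E_n\to0$. Step 2 for this map gives $\gamma\in Q_n$ with $\gamma e_n=e$. By Step 1, the orbit of $\varphi\circ\gamma$ is in the image of $s_a$.
\end{proof}

The concatenation of tuples makes $\cO=\bigoplus_n\cO_n$, where $\cO_n=X_A(n)_{Q_n}$, into a graded ring. We denote the class of a tuple by square brackets. Following \cite{EVW}, we put
\[
u=\sum_{a\in A}(a,a)\in X_A(2),
\]
and we denote by $U$ the right multiplication by $u$.

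\begin{prop}\label{prop:ring}
The map $U:\cO_{n-2}\to\cO_n$ is injective for all $n\geq2$, and bijective for $n\geq2r+4$.
\end{prop}

\begin{proof}
The case $n=2$ is clear, so let $n\geq3$. By \eqref{eq:hurwitz}, we have
\[
\sigma_1\sigma_2(a,a,b)=(b,a,a),\qquad\sigma_2\sigma_1(b,a,a)=(2b-a,2b-a,b).
\]
Hence $[a,a]$ is central in $\cO$, and $[b][a,a]=[b][2b-a,2b-a]$. For a tuple $\psi$ with span $P$, the class $[\psi][a,a]$ is therefore unchanged when $a$ is replaced by $2b-a$, for any entry $b$ of $\psi$. Products of two such reflections give the translations by $2(b-b')$, where $b$ and $b'$ are entries of $\psi$. These generate a group which is transitive on $P$, because $\ell$ is odd. So the map $s_a\circ s_a$ does not depend on $a\in P$.

Decompose $\cO_{n-2}$ and $\cO_n$ according to the span. Appending $(a,a)$ with $a\notin P$ strictly enlarges the span $P$. Thus $U$ is block triangular, with diagonal blocks $|P|\cdot(s_a\circ s_a)$. The result follows from Lemma \ref{lem:orbits}.
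\end{proof}

\paragraph{The vanishing line.}
We first treat the Koszul complex with coefficients in $X_A$.

\begin{lem}\label{lem:koszulA}
We have $Y_j(m)\otimes_{Q_m}X_A(m)=0$ if $m\geq j+2r+4$.
\end{lem}

\begin{proof}
This space is the homology in degree $j$ of the complex $W(m)=Z(m)\otimes_{Q_m}X_A(m)$, whose terms are $W(m)_j=\cO_{m-j}\otimes X_A(j)$. For $\psi\in A^j$, write $S_{1,j-1}\psi=\sum\pm(b,\psi')$, with $b\in A$ and $\psi'\in A^{j-1}$. The differential is
\[
\partial(z\otimes\psi)=\sum\pm\,z[b]\otimes\psi'.
\]
We define $\eta:W(m-2)_j\to W(m)_{j+1}$ by $\eta(z\otimes\psi)=\sum_{a\in A}z[a]\otimes(a,\psi)$. Since $S_{1,j}=1-\sigma_1(1\times S_{1,j-1})$, we find
\begin{align*}
\partial\eta(z\otimes\psi)&=Uz\otimes\psi-\sum_a\sum\pm\,z[a,2a-b]\otimes(a,\psi'),\\
\eta\partial(z\otimes\psi)&=\sum_a\sum\pm\,z[b,a]\otimes(a,\psi').
\end{align*}
By \eqref{eq:hurwitz}, we have $[a,2a-b]=[b,a]$. Hence $\partial\eta+\eta\partial=U\otimes1$. In particular, $U\otimes1:W(m-2)\to W(m)$ is a chain map.

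By Proposition \ref{prop:ring}, this chain map is injective, and it is surjective in degree $j$ if $m-j\geq2r+4$. Each $j$-cycle of $W(m)$ is then the image of a cycle $\xi$ of $W(m-2)$, so it is equal to $\partial\eta(\xi)$.
\end{proof}

The bound of Lemma \ref{lem:koszulA} depends on $r$. However, in degree $j$ a group of rank $j$ already detects all the homology.

\begin{prop}\label{prop:line}
Let $m\geq1$. If $Y_j(m)\neq0$, then $j\geq2$ and $m\leq3j+3$. In particular $m\leq9(j-1)$.
\end{prop}

\begin{proof}
The map $Z(m)_1\to Z(m)_0=\C$ is onto, and it is an isomorphism if $m=1$. For $m\geq2$, the image of $Z(m)_2$ is spanned by the differences $Q_{m-1}\gamma-Q_{m-1}\sigma_{m-1}\gamma$. By Theorem \ref{thm:onto}, the group $Q_m$ is generated by $Q_{m-1}$ and $\sigma_{m-1}$. So the quotient of $Z(m)_1$ by this image has dimension one. Hence $Y_0(m)=Y_1(m)=0$.

Now assume that $Y_j(m)\neq0$, and choose an irreducible representation $V$ with $Y_j(m)\otimes_{Q_m}V\neq0$. Then $Z(m)_j\otimes_{Q_m}V=V_{Q_{m-j}}$ is nonzero. By Lemma \ref{lem:test}, $V$ is a summand of $X_A(m)$ for $A=R^j$. Lemma \ref{lem:koszulA} with $r=j$ gives $m\leq3j+3$. Finally, $3j+3\leq9(j-1)$ for $j\geq2$.
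\end{proof}

\section{Stable homology of the congruence subgroups}\label{sec:stable}

Since $Y_0(m)=Y_1(m)=0$ for $m\geq1$, Theorem \ref{thm:decomposition} controls the homology in degree $k$ by the homology in lower degrees. By Proposition \ref{prop:line}, each degree costs at most nine strands. We run this induction twice.

\subsection{The constituents of the homology}

\begin{prop}\label{prop:rank}
Let $n\geq9k$, and let $V$ be a representation of $Q_n$ with no nonzero vector fixed by $Q_{n-9k}$. Then $H_k(\B_n,V)=0$.
\end{prop}

\begin{proof}
In this proof, $Q_{n-m}$ acts on the last $n-m$ coordinates. We argue by induction on $k$, for all $n$ and $V$. The case $k=0$ follows from Theorem \ref{thm:onto}. For $k\geq1$, we have $H_k(D(V))=0$ by Theorem \ref{thm:decomposition}. So $H_k(\B_n,V)=H_k(F_0)$ is a quotient of $H_{k+1}(D(V)/F_0)$. It thus suffices to prove that
\[
Y_j(m)\underset{Q_m}{\otimes}H_{k+1-j}(\B_{n-m},V)=0
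\]
for all $m\geq1$ and all $j\leq k+1$.

By Proposition \ref{prop:line}, we may assume that $j\geq2$ and $m\leq9(j-1)$. Then $k'=k+1-j$ is smaller than $k$, and $(n-m)-9k'\geq n-9k$. Hence the restriction of $V$ to $Q_{n-m}$ has no nonzero vector fixed by $Q_{n-m-9k'}$. The inductive hypothesis gives $H_{k'}(\B_{n-m},V)=0$.
\end{proof}

Together with \eqref{eq:kernel}, this completes the proof of Theorem C.

\subsection{Uniform stability for Hurwitz representations}

\textbf{In this subsection, $A$ is again an $R$-module generated by $r$ elements.} We abbreviate $C(n,X_A(n))$ by $C(n)$ and $D(X_A(n))$ by $D(n)$, and we take these complexes to be zero for $n<0$. There is a chain map
\[
U:C(n-2)\to C(n),\qquad v[\lambda]\longmapsto(v\otimes u)[\lambda,1,1].
\]
Let $J_k(n)$ be the homology in degree $k$ of its mapping cone.

\begin{prop}\label{prop:stability}
We have $J_k(n)=0$ if $n\geq2r+9k+4$.
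\end{prop}

\begin{proof}
We argue by induction on $k$. The space $J_0(n)$ is the cokernel of $U:\cO_{n-2}\to\cO_n$, so the case $k=0$ is given by Proposition \ref{prop:ring}. Let $k\geq1$.

The formula $v[i\,|\,j\,|\,\lambda]\mapsto(v\otimes u)[i\,|\,j\,|\,\lambda,1,1]$ defines a chain map $D(n-2)\to D(n)$. It preserves the filtrations, and the augmentations identify the induced map on homology with $U:\cO_{n-2}\to\cO_n$. The latter is injective by Proposition \ref{prop:ring}. Therefore the mapping cone of $D(n-2)\to D(n)$ has no homology in positive degrees.

This cone inherits a filtration. Since $X_A(n)=X_A(m)\otimes X_A(n-m)$, its $m$-th graded piece is
\[
\Big(Z(m)\underset{Q_m}{\otimes}X_A(m)\Big)\otimes\mathrm{Cone}\big(U:C(n-m-2)\to C(n-m)\big).
\]
The piece for $m=0$ is a subcomplex, with homology $J_*(n)$. As in the proof of Proposition \ref{prop:rank}, it suffices to show that the pieces for $m\geq1$ have no homology in degree $k+1$. By Proposition \ref{prop:line}, this holds if $J_{k+1-j}(n-m)=0$ whenever $2\leq j\leq k+1$ and $m\leq9(j-1)$. In that case
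\[
n-m\geq2r+9(k+1-j)+4,
\]
and the inductive hypothesis applies.
\end{proof}

Let $X'_A(n)\subset X_A(n)$ be the span of the vectors $\gamma v-v$, for $\gamma\in Q_n$ and $v\in X_A(n)$. It is the sum of the nontrivial isotypic components, and is in particular a direct summand.

\begin{thm}\label{thm:hurwitz}
If $n\geq2r+9k+11$, then $H_k(\B_n,X'_A(n))=0$. Equivalently, each component of $\Hur_n(A)$ has the rational homology of $\B_n$ in degree $k$.
\end{thm}

\begin{proof}
The two statements are equivalent because $X'_A(n)$ is the direct sum, over the orbits $O\subset A^n$, of the kernels of the split surjections $\C[O]\to\C$.

For $n\geq2r+9k+11$, Proposition \ref{prop:stability} gives $J_{k+1}(n+2)=0$. So the map
\[
U:H_k(\B_n,X_A(n))\longrightarrow H_k(\B_{n+2},X_A(n+2))
\]
is injective. As $X'_A(n)\otimes u\subset X'_A(n+2)$, it restricts to an injection of $H_k(\B_n,X'_A(n))$ into $H_k(\B_{n+2},X'_A(n+2))$. Iterating, we embed the first group into $H_k(\B_{n+2s},X'_A(n+2s))$ for every $s\geq0$. For large $s$, this group is zero by Theorem \ref{thm:LL}.
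\end{proof}

\subsection{Applications}

\subsubsection{Congruence subgroups of braid groups}

\begin{thm}\label{thm:main}
Let $n\geq27k+11$. Then $H_k(\B_n,V)=0$ for every nontrivial irreducible representation $V$ of $Q_n$. Consequently, for each subgroup $\Lambda$ of $\B_n$ containing $\B_n[\ell]$, the inclusion induces an isomorphism
\[
H_k(\Lambda,\Q)\cong H_k(\B_n,\Q).
\]
\end{thm}

\begin{proof}
If $V$ has no nonzero vector fixed by $Q_{n-9k}$, we apply Proposition \ref{prop:rank}. Otherwise, by Lemma \ref{lem:test}, $V$ is a summand of $X_A(n)$ for $A=R^{9k}$. Being nontrivial, it is a summand of $X'_A(n)$. Theorem \ref{thm:hurwitz} applies with $r=9k$, since $2r+9k+11=27k+11$.

By Shapiro's lemma, $H_k(\Lambda,\C)=H_k(\B_n,\C[\B_n/\Lambda])$. The representation $\C[\B_n/\Lambda]$ factors through $Q_n$ and contains the trivial representation exactly once. This proves the isomorphism over $\C$, and hence over $\Q$.
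\end{proof}

\begin{cor}\label{cor:uniform}
Let $n\geq27k+11$. For every finite abelian group $A$ of odd order, each component of $\Hur_n(A)$ has the rational homology of $\B_n$ in degree $k$.
\end{cor}

\begin{proof}
Take $\ell$ to be an odd multiple of the exponent of $A$. A component is a classifying space for the stabiliser of a tuple, and this stabiliser contains $\B_n[\ell]$.
\end{proof}

\subsubsection{Hyperelliptic curves with level structures}

Let $\Delta_g$ be the hyperelliptic mapping class group of the closed surface $\Sigma_g$. The subgroup $\Delta_g[\ell]$ is the kernel of its action on $H_1(\Sigma_g,R)$. It is the fundamental group of a component of the moduli space of hyperelliptic curves with full level $\ell$ structure.

\begin{cor}\label{cor:hyp}
If $k\geq1$ and $2g\geq27k+10$, then $H_k(\Delta_g[\ell],\Q)=0$.
\end{cor}

\begin{proof}
Let $n=2g+1$. By the theorem of Birman and Hilden (see \cite[Section 9.4]{FM}), lifting braids to the double cover defines a morphism $\B_n\to\Delta_g$. Its image is the stabiliser of a Weierstrass point and has finite index. Its kernel is the central infinite cyclic group generated by the square of the full twist. The resulting action on $H_1(\Sigma_g,R)$ is the action on $\ker\varepsilon$. Hence $\B_n[\ell]$ is a central extension by $\Z$ of a finite index subgroup $\Gamma$ of $\Delta_g[\ell]$.

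The abelianisation map $\B_n\to\Z$ is nonzero on this central subgroup. The Leray--Hirsch theorem thus gives
\[
H^k(\B_n[\ell],\Q)\cong H^k(\Gamma,\Q)\oplus H^{k-1}(\Gamma,\Q).
\]
By Theorem \ref{thm:main}, the left hand side has dimension $1$ if $k=1$ and is zero if $k\geq2$. So $H^k(\Gamma,\Q)=0$, and the transfer gives the result for $\Delta_g[\ell]$.
\end{proof}

\subsubsection{Class groups of quadratic function fields}

Let $\Conf_n$ be the scheme of monic squarefree polynomials of degree $n$. For $q$ odd and $f\in\Conf_n(\F_q)$, we denote by $\Cl_f$ the class group of $\F_q[t,\sqrt f]$. The passage from homology to point counts follows \cite[Sections 7 and 8]{EVW}. We repeat it in order to keep track of the constants.

\begin{thm}\label{thm:CL}
Let $A$ be a finite abelian group of odd order, and let $q$ be an odd prime power such that $|A|$ is coprime to $q(q-1)$. As $n$ tends to infinity through odd values,
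\[
\frac1{|\Conf_n(\F_q)|}\sum_{f\in\Conf_n(\F_q)}|\Surj(\Cl_f,A)|=1+O_{A,q}\Big(\big(2|A|\,q^{-1/18}\big)^n\Big).
\]
In particular, this average tends to $1$ if $q>(2|A|)^{18}$.
\end{thm}

\begin{proof}
We may assume that $A\neq0$. Let $\ell$ be its exponent and $r$ its number of generators. Let $\mathrm{Jac}_f$ be the Jacobian of the curve $y^2=f(t)$. The sets $\Surj(\mathrm{Jac}_f[\ell],A)$ are the fibres of a finite \'etale cover $\mathcal S\to\Conf_n$ over $\Z[1/2\ell]$. As $n$ is odd, $\Cl_f=\mathrm{Jac}_f(\F_q)$. By Lang's theorem, the coinvariants of Frobenius on $\mathrm{Jac}_f[\ell]$ are isomorphic to $\Cl_f/\ell\Cl_f$. So the sum in the statement is $|\mathcal S(\F_q)|$.

Over $\C$, the fibre of $\mathcal S$ is the $\B_n$-set $\Surj(\ker\varepsilon,A)$. It embeds in $A^n$, since $E_n=\ker\varepsilon\oplus Rv_n$. Theorem \ref{thm:salvetti} thus bounds the sum of the Betti numbers of $\mathcal S(\C)$ by $(2|A|)^n$. Let $\kappa$ be the least integer such that $2r+9\kappa+11>n$. We take $n$ large enough to have $\kappa\geq2$. By Theorem \ref{thm:hurwitz}, each component of $\mathcal S(\C)$ has the Betti numbers of $\Conf_n$ in degrees less than $\kappa$.

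By \cite[Proposition 7.7]{EVW}, applied as in that paper to the pullback to ordered configurations, $\mathcal S$ has the same Betti numbers over $\overline\F_q$ and over $\C$. Here \'etale cohomology is taken with $\Q_p$-coefficients, for a large auxiliary prime $p$. The cohomology of $\Conf_n$ injects into that of each component of $\mathcal S$. Counting dimensions, we obtain isomorphisms of Frobenius modules
\[
H^i(\mathcal S_{\overline\F_q})\cong H^0(\mathcal S_{\overline\F_q})\otimes H^i(\Conf_{n,\overline\F_q}),\qquad i<\kappa.
\]
For large $n$, exactly one geometric component of $\mathcal S$ is fixed by Frobenius. This is \cite[Lemma 8.9]{EVW}, applied to each primary part of $A$, and it uses that $q-1$ is prime to $|A|$.

In the Grothendieck--Lefschetz trace formula for the smooth $n$-dimensional variety $\mathcal S$, the degrees $i<\kappa$ therefore contribute $|\Conf_n(\F_q)|=q^n-q^{n-1}$. By Deligne's bounds and Poincar\'e duality, the other degrees contribute at most $(2|A|)^nq^{n-\kappa/2}$ in absolute value. The result follows, since $\kappa>(n-2r-11)/9$.
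\end{proof}

\begin{cor}\label{cor:density}
Let $\ell$ be an odd prime, and let $q$ be an odd prime power such that $\ell$ does not divide $q(q-1)$. Let $s\geq1$ satisfy $q>(2\ell^s)^{18}$. Consider the proportion of $f\in\Conf_n(\F_q)$ for which $|\Cl_f|$ is prime to $\ell$. As $n$ tends to infinity through odd values, each limit point $\theta$ of this proportion satisfies
\[
\Big|\,\theta-\prod_{i\geq1}(1-\ell^{-i})\Big|\leq\prod_{i=1}^s\frac1{\ell^i-1}.
\]
\end{cor}

\begin{proof}
Put $c_i=\prod_{h=1}^i(\ell^h-1)^{-1}$. If $\Cl_f$ has $\ell$-rank $\rho$, then
\[
c_i\,|\Surj(\Cl_f,(\Z/\ell)^i)|=\ell^{i(i-1)/2}\binom\rho i_\ell,
\]
where the last factor is a Gaussian binomial coefficient. The alternating sum of these numbers for $0\leq i\leq h$ is $1$ if $\rho=0$. If $\rho\geq1$, it telescopes by Pascal's rule to $(-1)^h\ell^{h(h+1)/2}\binom{\rho-1}h_\ell$. Hence the indicator function of the condition $\rho=0$ lies between the sums for $h=s-1$ and $h=s$.

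We average over $f$ and apply Theorem \ref{thm:CL} to the groups $(\Z/\ell)^i$ with $i\leq s$. This shows that $\theta$ lies between the partial sums of orders $s-1$ and $s$ of the series $\sum_i(-1)^ic_i$. These partial sums differ by $c_s$. The sum of the series also lies between them, and it is equal to $\prod_{i\geq1}(1-\ell^{-i})$ by Euler's identity.
\end{proof}

\begin{rem}
For fixed $q$, Theorem \ref{thm:CL} only determines the moments of the groups with $2|A|<q^{1/18}$. It does not give the full Cohen--Lenstra distribution over a fixed field $\F_q(t)$. The restriction now comes from the factor $|A|^n$ in the bound on the unstable Betti numbers, since the slope of the stable range is independent of $A$.
\end{rem}

\end{document}
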